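\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\loc}{{\rm loc}}

\begin{document}

\title[The Euler--Fourier system with large data]{Global solutions of the one-dimensional Euler--Fourier system with additive thermal pressure\\ via the inviscid limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the one-dimensional equations of an inviscid, heat-conducting fluid have global weak solutions for all initial data of finite relative energy and entropy. The pressure is the sum of a polytropic part, with any exponent $\gamma>1$, and a convex function of the temperature, and the Lagrangian conductivity is comparable to a power of $1+\theta$. This solves a problem posed by Serre for a class of fluids that contains the thermal Tait--Murnaghan law and polytropic gases with black-body radiation. The solutions may contain shocks and vacuum, conserve the total energy locally, and satisfy the Clausius--Duhem inequality. They are limits of solutions of the Navier--Stokes--Fourier system as the viscosity vanishes at fixed conductivity. The main estimates are a bound for the heat flux and an interaction estimate that excludes concentration of the energy flux.
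\end{abstract}

\keywords{Euler--Fourier system, heat conduction, large data, finite energy, vanishing viscosity, higher integrability, compensated compactness.}
\subjclass[2020]{35Q31, 35Q35, 35L65, 35B25, 35D30, 76N10}
\maketitle

\section{Introduction}

In fluids of small Prandtl number, such as liquid metals and radiating stellar matter, heat diffuses much faster than momentum. It is then natural to neglect the viscosity and keep the conduction. In one dimension and in the mass coordinate $x$, this gives the Euler--Fourier system
\begin{equation}\label{EF}
\begin{cases}
v_t-u_x=0,\\
u_t+p_x=0,\\
\big(e+\frac12u^2\big)_t+(pu)_x=(k\theta_x)_x,
\end{cases}
\qquad t>0,\ x\in\R.
\end{equation}
Here $v=1/\rho$ is the specific volume, $u$ the velocity, and $\theta>0$ the temperature. The pressure $p$, internal energy $e$, entropy $s$, and conductivity $k$ are functions of $(v,\theta)$. Conduction smooths the temperature but does not prevent shocks, so a global theory has to deal with weak solutions.

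\subsection*{The equation of state}
We consider fluids whose thermal pressure does not depend on the volume:
\begin{equation}\label{EOS}
p=P(v)+Q(\theta),\qquad e=\frac{\kappa v^{1-\gamma}}{\gamma-1}+c_v\theta+vR(\theta),\qquad s=c_v\log\theta+vQ'(\theta),
\end{equation}
where $c_v>0$ is a constant and $R:=\theta Q'-Q$. The Gibbs relation $\theta\dd s=\dd e+p\dd v$ holds. We assume that, for some $n\ge0$ and $C_*\geq 1$:
\begin{itemize}
\item[$(\mathcal H.1)$] $P(v)=\kappa v^{-\gamma}$ with $\gamma>1$ and $\kappa>0$.
\item[$(\mathcal H.2)$] $k\in C^\infty((0,\infty)^2)$ and $C_*^{-1}(1+\theta)^n\le k(v,\theta)\le C_*(1+\theta)^n$.
\item[$(\mathcal H.3)$] $Q\in C^\infty((0,\infty))$, $Q''\ge0$, and $|Q'(\theta)|\le C_*(1+\theta)^n$.
\end{itemize}
The convexity of $Q$ is equivalent to the positivity of the heat capacity $e_\theta=c_v+v\theta Q''$ at all states. Two standard examples are:
\begin{itemize}
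\item[(a)] $Q=\beta\theta-p_0$, with $k$ constant for instance. This is the Tait--Murnaghan law with thermal pressure for liquids and solids. It is the Mie--Gr\"uneisen law in which the Gr\"uneisen coefficient is proportional to $v$.
\item[(b)] $Q=\frac13a_R\theta^4$ and $k=k_0+k_1\theta^3$ with $a_R,k_0,k_1>0$. This is a polytropic gas in equilibrium with black-body radiation. The term $k_1\theta^3$ is the Rosseland conductivity at constant opacity, written in the mass coordinate.
\end{itemize}

\subsection*{Initial data}
We prescribe measurable data
\begin{equation}\label{data}
(v,u,\theta)|_{t=0}=(v_0,u_0,\theta_0),\qquad v_0>0,\ \theta_0>0\ \text{ a.e.},
\end{equation}
with a constant state at infinity. By a change of units and of frame, we take this state to be $(1,0,1)$ and $\kappa=\frac{(\gamma-1)^2}{4\gamma}$. Up to a constant, $\frac12u^2+e-s+p(1,1)v$ equals the relative free energy
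\[
H(v,u,\theta):=\tfrac12u^2+\Pi(v)+c_v(\theta-1-\log\theta)+v\Lambda(\theta),
\]
where
\[
\Pi(v):=\int_1^v\big(P(1)-P(\tau)\big)\dd\tau\ge0,\qquad
\Lambda(\theta):=\int_1^\theta(\tau-1)Q''(\tau)\dd\tau\ge0 .
\]
Our only assumption on the data is
\begin{equation}\label{E0}
\mathcal E_0:=\int_\R H(v_0,u_0,\theta_0)\dd x<\infty .
\end{equation}
Set $E:=e+\frac12u^2$. The functions $Q'$ and $R$ are bounded on $(0,2]$, and their derivatives lie between $0$ and $2\Lambda'$ on $[2,\infty)$. Hence
\begin{equation}\label{dom}
v+|u|+|E|+|s|\le C(1+H).
\end{equation}
In particular, the initial total energy $E_0$ and entropy $s_0$ are locally integrable.

\subsection*{Main objectives of the paper}
The first problem in Serre's list \cite{Serre} asks for a global-in-time theory of the Cauchy problem for the one-dimensional Euler--Fourier system, with data constrained essentially only by finite energy and entropy. We prove global existence for all data satisfying \eqref{E0}, under hypotheses $(\mathcal H)$. The solutions are obtained as $\e\to0^+$ from the Navier--Stokes--Fourier system with constant viscosity $\e\in(0,1]$:
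\begin{equation}\label{NSF}
\begin{cases}
v_t-u_x=0,\\
u_t+p_x=\e(\rho u_x)_x,\\
E_t+(pu)_x=(k\theta_x)_x+\e(\rho uu_x)_x .
\end{cases}
\end{equation}
The equation of state and the conductivity do not depend on $\e$. The ideal gas is not covered; see Remark \ref{scope}.

\subsection*{The state of the art}
For fixed $\e>0$, large solutions of systems of type \eqref{NSF} go back to Kazhikhov--Shelukhin \cite{KS} and Dafermos--Hsiao \cite{DH1}. For $\e=0$, small smooth data give global smooth solutions (Slemrod \cite{Slemrod}, Kawashima \cite{Kawashima}). Dafermos--Hsiao \cite{DH2} and Hrusa--Messaoudi \cite{HM} showed for special constitutive laws that large gradients lead to singularities. Bies--Cie\'slak \cite{BC} obtained global large solutions when the elastic stress is linear, a case without shocks. Compensated compactness has been applied to special thermoelastic laws by Chen--Dafermos \cite{CD} (non-conductors) and by Durek (see the account in \cite{JR}), and to a model with diffusive entropy by Frid--Holden--Karlsen \cite{FHK}. Marroquin \cite{Marroquin} studied an inviscid limit for a heat-conducting flow in which the thermal pressure vanishes together with the viscosity. We know of no global existence theorem for \eqref{EF} that admits shocks and all data of finite energy and entropy.

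For barotropic flow, the large-data theory was developed by DiPerna \cite{DiPerna}, Ding--Chen--Luo \cite{DCL}, Lions--Perthame--Tadmor \cite{LPT}, and Lions--Perthame--Souganidis \cite{LPS}. Finite-energy solutions were introduced by LeFloch--Westdickenberg \cite{LW}, and Chen--Perepelitsa \cite{CP} obtained them from the Navier--Stokes equations; see \cite{CHWY,CCCY} for later developments. Our starting point is the work of Carrillo--Chen--Yuan--Zatorska \cite{CCYZ}. There the inviscid limit is carried out in the presence of nonlocal forces. The forces are first bounded in $L^2$ with respect to the mass. Once this is done, the Bresch--Desjardins estimate, the higher integrability estimates, and the compactness framework of \cite{CP} all survive.

We treat $-Q(\theta)_x$ as such a force. Three further points have to be settled.
\begin{itemize}
\item[(1)] The force is generated by the heat equation, whose source contains the viscous dissipation, and that dissipation is fed by the force. We close this loop in Lemma \ref{L:heat}.
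\item[(2)] The total energy is now a conserved quantity, so we must pass to the limit in its flux $pu$. The usual special entropy bounds this flux only in $L^1$. We gain a positive power from an interaction functional built on two weak entropies (Lemma \ref{L:flux}). The resulting viscous terms are controlled for every $\gamma>1$ by Lemma \ref{L:visc}.
\item[(3)] There is no uniform bound on $\theta_t$. The compactness of $\theta$ comes from the fact that $s$ is affine in $v$ and increasing in $\theta$ (Lemma \ref{L:theta}).
\end{itemize}

Section \ref{S2} contains the definitions and the main theorems. The basic uniform estimates are proved in \S\ref{S3}, and the inviscid limit in \S\ref{S4}. The two appendices construct the approximate data and the viscous solutions.

\section{Definitions and Main Theorems}\label{S2}

\subsection{Entropy and entropy flux pairs}
Throughout the paper,
\[
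\rho:=\frac1v,\qquad \sigma:=\frac{\gamma-1}{2},\qquad y:=\rho^\sigma,\qquad U:=1+|u|+y,\qquad \langle z\rangle:=\sqrt{1+z^2}.
\]
Note that $\rho y^2=\rho^\gamma$ and $(\dd y/\dd v)^2=-P'(v)$. Let $\omega$ be the probability measure on $(-1,1)$ with density proportional to $(1-\xi^2)^{\frac{3-\gamma}{2(\gamma-1)}}$. For $\psi\in C^2(\R)$, set
\begin{equation}\label{pair}
h^\psi(v,u):=\int\psi(u+y\xi)\dd\omega(\xi),\qquad
g^\psi(v,u):=\sigma\rho y\int\xi\,\psi(u+y\xi)\dd\omega(\xi).
\end{equation}
Then $(\eta^\psi,q^\psi):=(\rho h^\psi,\rho uh^\psi+g^\psi)$ is a weak entropy pair of the isentropic Euler equations with pressure $\kappa\rho^\gamma$; see \cite{LPT}. In the variables $(v,u)$, this means that
\begin{equation}\label{compat}
g^\psi_u=-h^\psi_v,\qquad g^\psi_v=P'(v)h^\psi_u .
\end{equation}
The choice $\psi(z)=z$ gives the pair $(u,P)$.

\subsection{Existence of solutions to the Euler--Fourier system}
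A vacuum region has volume but no mass. As in Wagner \cite{Wagner}, the specific volume is therefore a Radon measure
\[
\bv(t)=v(t,\cdot)\dd x+\bv^{\rm s}(t),
\]
whose singular part $\bv^{\rm s}$ represents the vacuum. The functions $p$ and $k$ are evaluated at the density $v$ of the absolutely continuous part. When $\theta(t,\cdot)$ is continuous and positive, the total energy and the entropy are the measures
\[
\mathbf E:=\Big(\frac{u^2}2+\frac{\kappa v^{1-\gamma}}{\gamma-1}+c_v\theta\Big)\dd x+R(\theta)\bv,\qquad
\mathbf S:=c_v\log\theta\dd x+Q'(\theta)\bv .
\]
If $\bv^{\rm s}=0$, they reduce to $E\dd x$ and $s\dd x$.

\begin{definition}\label{def}
A triple $(\bv,u,\theta)$ is a global finite-energy entropy solution of \eqref{EF} and \eqref{data} if the following hold.
\begin{enumerate}
\item[\rm(i)] The measures $\bv(t)\ge0$ are weakly-$*$ continuous in $t\geq0$, and $v>0$ a.e. For every $T>0$ and every bounded interval $K$,
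\[
\log\theta\in L^2(0,T;H^1(K)),\qquad \theta\in L^{n+1}(0,T;L^\infty(K)),
\]
and $u^2$, $v^{1-\gamma}$, $p$, $pu$, $k\theta_x$, $k\theta_x/\theta$ belong to $L^1((0,T)\times K)$.
\item[\rm(ii)] For every $\varphi\in C_c^1([0,\infty)\times\R)$,
\begin{align*}
&\int_0^\infty\langle\bv,\varphi_t\rangle\dd t-\iint u\varphi_x\dd x\dd t+\int v_0\varphi(0,x)\dd x=0,\\
&\iint(u\varphi_t+p\varphi_x)\dd x\dd t+\int u_0\varphi(0,x)\dd x=0,\\
&\int_0^\infty\langle\mathbf E,\varphi_t\rangle\dd t+\iint(pu-k\theta_x)\varphi_x\dd x\dd t+\int E_0\varphi(0,x)\dd x=0 .
\end{align*}
\item[\rm(iii)] For every such $\varphi\ge0$,
\[
\int_0^\infty\langle\mathbf S,\varphi_t\rangle\dd t+\iint\Big(\frac{k\theta_x^2}{\theta^2}\varphi-\frac{k\theta_x}{\theta}\varphi_x\Big)\dd x\dd t+\int s_0\varphi(0,x)\dd x\le0 .
\]
\item[\rm(iv)] For a.e. $t>0$,
\[
\int_\R H(v,u,\theta)(t)\dd x+\int_\R\big(\kappa+\Lambda(\theta)\big)\dd\bv^{\rm s}(t)+\int_0^t\!\!\int_\R\frac{k\theta_x^2}{\theta^2}\dd x\dd\tau\le\mathcal E_0 .
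\]
\end{enumerate}
\end{definition}

\begin{theorem}[Existence for the Euler--Fourier system]\label{T1}
Assume \eqref{EOS} and $(\mathcal H.1)$--$(\mathcal H.3)$. For all data \eqref{data} satisfying \eqref{E0}, system \eqref{EF} has a global finite-energy entropy solution.
\end{theorem}

\begin{remark}\label{scope}
The hypotheses restrict the fluid in two ways. First, $p_{v\theta}=0$. For the ideal gas the isothermal entropy pairs depend on $\theta$, so their balance laws contain $\theta_t$, and we do not solve Serre's problem in that case. Second, the Eulerian conductivity is $kv$. It may be any smooth positive function, a constant for example, on any given compact set of states, but $(\mathcal H.2)$ prescribes its size at extreme states. We make no claim about uniqueness.
\end{remark}

\subsection{The viscous solutions and their inviscid limit}
We take approximate data with
\begin{equation}\label{A1}
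(v_0^\e-1,u_0^\e,\theta_0^\e-1)\in H^1(\R),\qquad \inf v_0^\e>0,\qquad\inf\theta_0^\e>0 .
\end{equation}
Denote their free energy by $\mathcal E_0^\e$. We assume that, with $C_0$ independent of $\e$,
\begin{gather}
\mathcal E_0^\e+\e^2\int_\R|(\log v_0^\e)_x|^2\dd x\le C_0,\label{A2}\\
\mathcal E_0^\e\to\mathcal E_0,\qquad (v_0^\e,u_0^\e,E_0^\e,s_0^\e)\to(v_0,u_0,E_0,s_0)\ \text{ in }L^1_\loc(\R).\label{A3}
\end{gather}
Such data are constructed in Appendix \ref{AppA}. A \emph{strong solution} of \eqref{NSF} on $[0,T]$ is a solution with
\[
(v-1,u,\theta-1)\in C([0,T];H^1(\R)),\qquad u_x,\theta_x\in L^2(0,T;H^1(\R)),\qquad \inf v>0,\quad \inf\theta>0 .
\]
By Lemma \ref{L:global}, the data \eqref{A1} generate a strong solution $(v^\e,u^\e,\theta^\e)$ for all time. Theorem \ref{T1} is thus a consequence of the following result.

\begin{theorem}[Inviscid limit at fixed conductivity]\label{T2}
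Assume the hypotheses of Theorem \ref{T1} and \eqref{A1}--\eqref{A3}. Every sequence $\e\to0^+$ has a subsequence along which
\begin{align*}
&(v^\e,u^\e)\to(v,u)&&\text{a.e. in }(0,\infty)\times\R,\\
&v^\e(t)\dd x\overset{*}{\rightharpoonup}\bv(t)&&\text{for every }t\ge0,\\
&\theta^\e(t)\to\theta(t)&&\text{locally uniformly in $x$, for a.e. }t>0,\\
&\big((u^\e)^2,p^\e,p^\e u^\e\big)\to(u^2,p,pu)&&\text{in }L^1_\loc([0,\infty)\times\R).
\end{align*}
The limit $(\bv,u,\theta)$ is a global finite-energy entropy solution of \eqref{EF} and \eqref{data}.
\end{theorem}

\begin{remark}\label{R:Euler}
The limit also satisfies the Eulerian mass and momentum equations in the usual distributional sense, across the vacuum; see \eqref{Eul}.
\end{remark}

\section{Uniform Estimates of Approximate Solutions}\label{S3}

Fix $T>0$ and a strong solution with data satisfying \eqref{A1}--\eqref{A2}. We omit the superscript $\e$, and write $\|\cdot\|$ for the norm of $L^2(\R)$ and $\iint$ for the integral over $(0,T)\times\R$. Constants $C$ depend only on $C_0$, $T$, and the constitutive laws, and also on the interval $K$ or the cut-off $\chi$ when one is present.

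The last equation of \eqref{NSF} is equivalent to each of
\begin{gather}
(c_v+v\theta Q'')\theta_t+\theta Q'u_x=(k\theta_x)_x+\e\rho u_x^2,\label{heat}\\
s_t=\Big(\frac{k\theta_x}{\theta}\Big)_x+\frac{k\theta_x^2}{\theta^2}+\frac{\e\rho u_x^2}{\theta}.\label{entropy}
\end{gather}

\subsection{Basic energy estimate}

\begin{lemma}\label{L:basic}
For $t\in[0,T]$,
\begin{equation}\label{basic}
\int_\R H(t)\dd x+\int_0^t\!\!\int_\R\Big(\frac{k\theta_x^2}{\theta^2}+\frac{\e\rho u_x^2}{\theta}\Big)\dd x\dd\tau=\mathcal E_0^\e .
\end{equation}
Consequently, at each time and for every interval $J$ of length one,
\begin{equation}\label{basic2}
\|u\|+\|y-1\|+|\{v\le\tfrac12\}|+\int_{\{\theta\ge2\}}\theta\dd x+\int_J(v+|\log\theta|)\dd x\le C .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{NSF} and \eqref{entropy},
\[
H_t+\frac{k\theta_x^2}{\theta^2}+\frac{\e\rho u_x^2}{\theta}
=\Big((p(1,1)-p)u+\e\rho uu_x+\big(1-\tfrac1\theta\big)k\theta_x\Big)_x ,
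\]
which gives \eqref{basic}. The function $\Pi$ is comparable to $y^2$ near $v=0$, to $(v-1)^2$ near $v=1$, and to $v$ near infinity. Also, $\theta-1-\log\theta$ is comparable to $\theta$ on $[2,\infty)$ and to $|\log\theta|$ on $(0,\frac12]$. This gives \eqref{basic2}.
\end{proof}

\subsection{Estimate of the heat flux}
The next lemma plays the role that the second moment estimate plays in \cite{CCYZ}: it bounds the force. We use a bounded multiplier in the heat equation, a familiar device for equations with $L^1$ sources \cite{BG,Feireisl}. Set
\[
\Theta(t):=\sup_{x\in\R}\theta(t,x)\ge1,\qquad \ell:=\frac{4n+7}{4n+6}>1 .
\]

\begin{lemma}\label{L:heat}
We have
\begin{equation}\label{heatest}
\int_0^T\Big(\|k\theta_x\|^\ell+\|Q(\theta)_x\|^\ell+\Theta^{n+\frac74}\Big)\dd t+\e\iint\rho u_x^2\le C .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal F:=\int_0^T\|k\theta_x\|\dd t$, which is finite for a strong solution. By $(\mathcal H.2)$--$(\mathcal H.3)$, $|Q(\theta)_x|\le C|k\theta_x|$. The mechanical energy identity
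\[
\frac{\rm d}{{\rm d}t}\int\Big(\frac{u^2}2+\Pi(v)\Big)\dd x+\e\int\rho u_x^2\dd x=-\int uQ(\theta)_x\dd x
\]
and \eqref{basic2} yield
\begin{equation}\label{mech}
\e\iint\rho u_x^2\le C(1+\mathcal F).
\end{equation}

Let $b$ be a nondecreasing, locally Lipschitz function that vanishes on $(0,2]$, and set
\[
B(v,\theta):=\int_2^\theta b(\tau)\big(c_v+v\tau Q''(\tau)\big)\dd\tau\ge0 .
\]
The function $b\theta Q'-B_v$ depends only on $\theta$, and its derivative is $(\theta b)'Q'$. Multiplying \eqref{heat} by $b(\theta)$ and integrating by parts, we obtain
\begin{equation}\label{renorm}
\frac{\rm d}{{\rm d}t}\int B\dd x+\int b'(\theta)k\theta_x^2\dd x=\e\int b(\theta)\rho u_x^2\dd x+\int(\theta b)'\,u\,Q(\theta)_x\dd x .
\end{equation}
Choose $b=(2^{-1/4}-\theta^{-1/4})_+$. Then $b$ and $(\theta b)'$ are bounded, and $B\le CH$. We use \eqref{mech}--\eqref{renorm} on $\{\theta>2\}$ and \eqref{basic} on $\{\theta\le2\}$ to get
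\begin{equation}\label{D}
\int_0^TD\dd t\le C(1+\mathcal F),\qquad D(t):=\int\frac{k\theta_x^2}{(1+\theta)^{5/4}}\dd x .
\end{equation}

Since $\theta\to1$ at infinity,
\[
\Theta^{\frac n2+\frac78}\le C+C\int_{\{\theta\ge2\}}\theta^{\frac n2-\frac18}|\theta_x|\dd x
\le C+CD^{\frac12}\Big(\int_{\{\theta\ge2\}}\theta\dd x\Big)^{\frac12}.
\]
Thus $\Theta^{n+7/4}\le C(1+D)$, and
\[
\|k\theta_x\|^2\le C\Theta^{n+\frac54}D\le C(1+D)^{1+\frac{4n+5}{4n+7}}=C(1+D)^{2/\ell}.
\]
By H\"older's inequality and \eqref{D},
\[
\mathcal F^\ell\le C\int_0^T\|k\theta_x\|^\ell\dd t\le C(1+\mathcal F).
\]
As $\ell>1$, this gives $\mathcal F\le C$, and \eqref{heatest} follows.
\end{proof}

\subsection{Higher-order estimates of the density}
We now use the effective velocity of Kanel' \cite{Kanel} and Bresch--Desjardins \cite{BD}, with a force as in \cite{CCYZ}.

\begin{lemma}\label{L:BD}
We have
\begin{equation}\label{BD}
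\sup_{[0,T]}\e^2\|(\log\rho)_x\|^2+\e\iint\rho y_x^2\le C .
\end{equation}
Moreover, $y\le C/\e$ and $\log v\le C/\e$ on $[0,T]\times\R$.
\end{lemma}

\begin{proof}
Since $\rho u_x=(\log v)_t$, the function $w:=u-\e(\log v)_x$ satisfies $w_t+P(v)_x=-Q(\theta)_x$. Hence
\[
\frac{\rm d}{{\rm d}t}\int\Big(\frac{w^2}2+\Pi(v)\Big)\dd x+\e\int\rho y_x^2\dd x=-\int wQ(\theta)_x\dd x\le\|w\|\,\|Q(\theta)_x\| .
\]
Together with \eqref{A2}, \eqref{basic2}, and \eqref{heatest}, this gives \eqref{BD}. Next,
\[
y\le2+\sigma\int_{\{y\ge2\}}y\,|(\log\rho)_x|\dd x\le2+2\sigma\|y-1\|\,\|(\log\rho)_x\|\le C/\e .
\]
By \eqref{basic2}, every unit interval contains a point where $v\le C$. So \eqref{BD} also gives $\log v\le C/\e$.
\end{proof}

\subsection{Estimate of the viscous fluxes}
Fix
\[
a:=\frac{\gamma-1}{3\gamma}\in\big(0,\tfrac13\big).
\]

\begin{lemma}\label{L:visc}
For $\chi\in C_c(\R)$ with $0\le\chi\le1$,
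\begin{equation}\label{visc}
\e\iint\chi\rho U^{2+2a}\le C\e^a\Big(1+\iint\chi\rho^\gamma U\Big)^{1/\gamma}.
\end{equation}
\end{lemma}

\begin{proof}
Choose $L$, independent of $\e$, such that $\|u\|\le L$ and $1+y\le L/\e$. Put $f:=(|u|-L/\e)_+$. Fix a time and a closed interval $J$ of length $\e^2$. The function $f$ vanishes somewhere in $J$, since otherwise $\int_Ju^2\dd x>L^2$. Therefore $\sup_Jf^2\le\e^2\int_Ju_x^2\dd x$. By \eqref{BD}, the oscillation of $\log\rho$ on $J$ is at most $\e\|(\log\rho)_x\|\le C$. It follows that
\[
\int_J\rho f^4\dd x\le L^2\,\sup_J\rho\ \sup_Jf^2\le C\e^2\int_J\rho u_x^2\dd x .
\]
Summing over a partition of $\R$ and using \eqref{heatest}, we find $\e\iint\rho f^4\le C\e^2$.

Where $|u|\ge2L/\e$, we have $1\le U\le3f$. This set thus contributes at most $C\e^2$ to the left side of \eqref{visc}. Elsewhere $\e U\le3L$. Since $1+3a=2-\frac1\gamma$, we have there
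\[
\e\rho U^{2+2a}\le C\e^a\rho U^{1+3a}=C\e^a(\rho^\gamma U)^{\frac1\gamma}(U^2)^{1-\frac1\gamma}.
\]
We conclude by H\"older's inequality, because $\iint\chi U^2\le C$.
\end{proof}

\section{The Inviscid Limit}\label{S4}

\subsection{Choice of a special entropy pair}
By \eqref{compat}, each pair $(h,g)=(h^\psi,g^\psi)$ satisfies
\begin{equation}\label{bal}
h_t+G_x=S,\qquad G:=g-\e\rho u_xh_u,\qquad S:=-\e\rho u_x(h_u)_x-h_uQ(\theta)_x .
\end{equation}
Formula \eqref{pair} gives $|(h_u)_x|\le\|\psi''\|_{L^\infty}(|u_x|+|y_x|)$. By Lemmas \ref{L:heat} and \ref{L:BD},
\begin{equation}\label{prod}
\e\iint\rho|u_x(h_u)_x|\le C\|\psi''\|_{L^\infty}.
\end{equation}
If $\psi'$ and $\psi''$ are bounded, $S$ is therefore bounded in $L^1((0,T)\times K)$ for every bounded interval $K$.

Let $(h^\#,g^\#)$ be generated by $\psi^\#(z):=z\langle z\rangle$. This is a smooth version of the special pair used in \cite{LPT,CP,CCYZ}. Set
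\[
\tilde h:=h^\#-b_0u,\qquad \tilde g:=g^\#-b_0P(v)-b_1,
\]
with the constants chosen so that $\tilde h_u(1,0)=\tilde g(1,0)=0$. This pair also satisfies \eqref{bal} and \eqref{prod}; denote its flux and source by $\tilde G$ and $\tilde S$. Since $\psi^\#$ is odd and has a bounded second derivative, $\tilde h(v,0)=0$ and
\[
|\tilde h_u|\le C(|u|+|y-1|),\qquad|\tilde h|\le C|u|\,(|u|+|y-1|).
\]
Hence \eqref{basic2}, \eqref{heatest}, and \eqref{prod} give the global bound
\begin{equation}\label{tilde}
\sup_{[0,T]}\int_\R|\tilde h|\dd x+\iint|\tilde S|\le C .
\end{equation}
Let $\phi$ be continuous and bounded, with $\phi_t\in L^1(0,T;L^\infty)$ and with $\phi_x$ bounded and compactly supported. Testing \eqref{bal} with $\phi$, we obtain
\begin{equation}\label{test}
\Big|\iint\big(\tilde h\phi_t+\tilde G\phi_x\big)\Big|\le C\|\phi\|_{L^\infty}.
\end{equation}
There is no contribution from $x=\pm\infty$, since $\tilde G\in L^2((0,T)\times\R)$ for each fixed $\e$.

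\subsection{Higher integrability of the energy flux and of the velocity}
We take for $\phi$ the primitive of a second entropy. This produces an interaction functional of the type used by Bony \cite{Bony} in kinetic theory; see also \cite{GP}.

\begin{lemma}\label{L:flux}
For every bounded interval $K$,
\begin{equation}\label{flux}
\int_0^T\!\!\int_K\rho^\gamma U^{1+a}\dd x\dd t\le C,\qquad
\e\int_0^T\!\!\int_K\rho|u_x|U\dd x\dd t\le C\e^{a/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\alpha\in\{0,a\}$, and let $(h^1,g^1)$ be generated by $\psi_1(z):=\langle z\rangle^\alpha$. Denote by $G^1$ and $S^1$ the flux and source in \eqref{bal}. For $\alpha=0$, we have $h^1=1$ and $G^1=S^1=0$.

\smallskip
\noindent\emph{Step 1. Positivity.} Write $z=u+y\xi$, $z'=u+y\xi'$, and $\zeta:=\psi^\#/\psi_1$. Symmetrizing in $(\xi,\xi')$, we find
\[
g^\#h^1-h^\#g^1=\frac{\sigma\rho y}{2}\int\!\!\int(\xi-\xi')\big(\zeta(z)-\zeta(z')\big)\psi_1(z)\psi_1(z')\dd\omega(\xi)\dd\omega(\xi').
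\]
Since $\zeta'(z)\ge\langle z\rangle^{1-\alpha}$, the integrand is nonnegative. Restrict $\xi,\xi'$ to $[\frac12,1]$ if $u\ge0$, and to $[-1,-\frac12]$ if $u<0$. Then $\langle\cdot\rangle\ge U/4$ on the segment joining $z$ and $z'$. Using $z-z'=y(\xi-\xi')$ and $\rho y^2=\rho^\gamma$, we obtain
\begin{equation}\label{pos}
g^\#h^1-h^\#g^1\ge c_0\rho^\gamma U^{1+\alpha}
\end{equation}
for some $c_0=c_0(\gamma)>0$. In particular, $g^\#\ge0$.

\smallskip
\noindent\emph{Step 2. The remaining terms.} Clearly $0<h^1\le U^\alpha$ and $|h^1_u|\le\alpha$. We claim that
\begin{equation}\label{g1}
|g^1|\le C\rho^\gamma U^{\alpha-1},\qquad|\tilde hh^1_u|\le C(U^{1+\alpha}+\alpha y^2).
\end{equation}
If $y\le\frac12(1+|u|)$, then $|\psi_1'|\le CU^{\alpha-1}$ on $[u-y,u+y]$. Both bounds follow, the first because $\int\xi\dd\omega=0$. If $y>\frac12(1+|u|)$, then $U\le3y$. In that case $|g^1|\le\sigma\rho yU^\alpha\le3\sigma\rho^\gamma U^{\alpha-1}$ and $|\tilde h|\le Cy^2$. This proves \eqref{g1}.

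We have
\[
\tilde Gh^1-\tilde hG^1=(g^\#h^1-h^\#g^1)-(b_0P+b_1)h^1+b_0ug^1-\e\rho u_x\big(\tilde h_uh^1-\tilde hh^1_u\big).
\]
The second and third terms on the right are bounded by $C(1+\rho^\gamma)U^\alpha$. This is at most $\frac{c_0}2\rho^\gamma U^{1+\alpha}+CU$, since $\rho$ is bounded where $U$ is bounded. The last term is bounded by
\[
C\e\rho u_x^2+C\e\rho U^{2+2a}+C\alpha\e\rho y^4,
\]
and $\e\rho y^4\le C\rho^\gamma U$ because $\e y\le C$. Hence
\begin{equation}\label{lower}
\frac{c_0}2\rho^\gamma U^{1+\alpha}\le\tilde Gh^1-\tilde hG^1+C\big(U+\e\rho u_x^2+\e\rho U^{2+2a}+\alpha\rho^\gamma U\big).
\end{equation}

\smallskip
\noindent\emph{Step 3. The test function.} Let $\chi\in C_c^\infty(\R)$ with $0\le\chi\le1$, and put
\[
\phi(t,x):=\int_{-\infty}^x\chi h^1\dd x'.
\]
Then $0\le\phi\le C$ by \eqref{basic2}, and
\[
\phi_x=\chi h^1,\qquad\phi_t=-\chi G^1+\int_{-\infty}^x(\chi'G^1+\chi S^1)\dd x'.
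\]
From \eqref{tilde} and \eqref{test},
\[
\iint\chi(\tilde Gh^1-\tilde hG^1)\le C+C\iint\big(|\chi'G^1|+|\chi S^1|\big).
\]
Set $\mathcal X_\alpha:=\iint\chi\rho^\gamma U^{1+\alpha}$, which is finite for fixed $\e$. By \eqref{lower} and Lemma \ref{L:visc},
\begin{equation}\label{X}
\mathcal X_\alpha\le C(1+\mathcal X_0)^{1/\gamma}+C\alpha\mathcal X_0+C\iint\big(|\chi'G^1|+|\chi S^1|\big).
\end{equation}

For $\alpha=0$, the last two terms vanish. Since $\gamma>1$, we get $\mathcal X_0\le C$ for every $\chi$. For $\alpha=a$, the source $S^1$ is locally bounded in $L^1$, and
\[
|G^1|\le C(1+\rho^\gamma+\e\rho u_x^2)
\]
is locally bounded in $L^1$ by the case $\alpha=0$ with a wider cut-off. So \eqref{X} gives $\mathcal X_a\le C$, which is the first bound in \eqref{flux}. The second follows from the Cauchy--Schwarz inequality, \eqref{heatest}, and \eqref{visc}.
\end{proof}

Introduce the Eulerian position
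\[
r(t,x):=\int_0^xv_0^\e\dd x'+\int_0^tu(\tau,x)\dd\tau,\qquad\text{so that}\quad r_x=v,\quad r_t=u .
\]
By \eqref{basic2}, $|\int_0^1r\dd x|+\int_0^1v\dd x\le C$, and so $|r(t,0)|\le C$. Using \eqref{basic2} again,
\begin{equation}\label{r}
\tfrac12|x|-C\le|r(t,x)|\le C(1+|x|)\qquad\text{for }t\in[0,T].
\end{equation}
Thus bounded sets in $x$ and in $r$ correspond to each other, uniformly in $\e$.

\begin{lemma}\label{L:cubic}
For every bounded interval $K$, $\displaystyle\int_0^T\!\!\int_K(|u|^3+y^3)\dd x\dd t\le C$.
\end{lemma}

\begin{proof}
The bound for $y$ follows from $y^3\le1+\rho^\gamma y$ and \eqref{flux}. For $u$, choose $\chi\in C_c^\infty(\R)$, independent of $\e$, with $0\le\chi\le1$ and $\chi(r(t,x))=1$ for $x\in K$. By \eqref{r}, $\chi(r)$ vanishes for $x$ outside a fixed bounded interval $K'$. Taking $\phi=\int_{-\infty}^{r(t,x)}\chi$ in \eqref{test}, we obtain
\[
\iint\chi(r)\big(uh^\#+vg^\#-b_0u^2-b_0\kappa y^2-b_1v-\e u_x\tilde h_u\big)\le C .
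\]
We have $h^\#_u\ge\int|u+y\xi|\dd\omega\ge|u|$, so $uh^\#\ge\frac12|u|^3$. Also $g^\#\ge0$. The next three terms are controlled by \eqref{basic2}. Finally,
\[
\e|u_x\tilde h_u|\le\e\rho u_x^2+C\e(v+y^2+vu^2).
\]
Since $\int_{K'}v\dd x\le C$, the Cauchy--Schwarz inequality gives $\sup_{K'}u^2\le C+C\int\rho u_x^2\dd x$. Therefore $\e\int_0^T\!\int_{K'}vu^2\dd x\dd t\le C$ by \eqref{heatest}, and the lemma follows.
\end{proof}

\subsection{Compactness of the density and the velocity}
We now restore the superscript $\e$. Subsequences are not relabeled, and they are chosen for all $T$ and $K$ by a diagonal argument. We use the following result of Chen--Perepelitsa \cite{CP}, in the form stated in \cite[Theorem 4.4]{CCYZ}.

\begin{theorem}[Chen--Perepelitsa]\label{CP}
Let $\gamma>1$, and let $\hat\rho^\e\geq 0$ and $\hat m^\e=\hat\rho^\e\hat u^\e$ be functions of $(t,r)\in(0,\infty)\times\R$. Assume that:
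\begin{enumerate}
\item[\rm(i)] $(\hat\rho^\e)^{\gamma+1}+(\hat\rho^\e)^{\gamma+\sigma}+\hat\rho^\e|\hat u^\e|^3$ is bounded in $L^1((0,T)\times K)$ for every $T>0$ and every bounded interval $K$;
\item[\rm(ii)] $\partial_t\eta^\psi(\hat\rho^\e,\hat m^\e)+\partial_rq^\psi(\hat\rho^\e,\hat m^\e)$ is precompact in $H^{-1}_\loc$ for every $\psi\in C_c^2(\R)$.
\end{enumerate}
Then a subsequence of $(\hat\rho^\e,\hat m^\e)$ converges almost everywhere.
\end{theorem}

\begin{lemma}\label{L:vu}
Along a subsequence, $(v^\e,u^\e)\to(v,u)$ a.e., with $0<v<\infty$. Moreover, $v^\e(t)\dd x\overset{*}{\rightharpoonup}\bv(t)$ for every $t\ge0$, where $\bv$ is weakly-$*$ continuous and its absolutely continuous part is $v(t,\cdot)\dd x$ for a.e. $t$.
\end{lemma}

\begin{proof}
\emph{Step 1. Eulerian compactness.} Let $X^\e(t,\cdot)$ be the inverse of $r^\e(t,\cdot)$, and let a hat denote composition with $X^\e$. Then $X^\e_r=\hat\rho^\e$, $X^\e_t=-\hat m^\e$, and $\dd x=\hat\rho^\e\dd r$. In the mass coordinate, condition (i) of Theorem \ref{CP} is a local bound for $\rho^\gamma+y^3+|u|^3$. It holds by \eqref{r} and Lemmas \ref{L:flux}--\ref{L:cubic}.

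Let $\psi\in C_c^2(\R)$. In the variables $(t,r)$, equation \eqref{bal} reads
\[
\partial_t\eta^\psi+\partial_rq^\psi=\partial_r\big(\e\hat h_u\hat u^\e_r\big)+\hat\rho^\e\hat S .
\]
The last term is locally bounded in $L^1(\dd r\dd t)$. The first tends to zero in $H^{-1}_\loc$, since $h_u$ is bounded and
\[
\e^2\iint|\hat u_r^\e|^2\dd r\dd t=\e^2\iint\rho^\e|u^\e_x|^2\dd x\dd t\le C\e .
\]
Because $\psi$ has compact support, $|\eta^\psi|+|q^\psi|\le C(\rho+\rho^{1+\sigma})$. By \eqref{flux}, $(\hat\rho^\e)^{\gamma+1+\sigma}$ is locally bounded in $L^1$, and $\frac{\gamma+1+\sigma}{1+\sigma}>2$. So the left side is bounded in $W^{-1,p_1}_\loc$ for some $p_1>2$. Murat's lemma \cite{Murat} states that such a sequence is precompact in $H^{-1}_\loc$ if it is the sum of a sequence precompact in $H^{-1}_\loc$ and a sequence bounded in $L^1_\loc$. This gives (ii).

Hence $(\hat\rho^\e,\hat m^\e)\to(\hat\rho,\hat m)$ a.e. and, by (i), in $L^1_\loc$. The functions $X^\e$ are bounded in $W^{1,1}_\loc\cap L^\infty_\loc$. We may thus assume that $X^\e\to X$ a.e., with $X_r=\hat\rho$.

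\smallskip
\noindent\emph{Step 2. Return to the mass coordinate.} For a.e. $t$, the map $X(t,\cdot)$ is nondecreasing and locally absolutely continuous. By \eqref{r}, it maps $\R$ onto $\R$. It therefore pushes $\hat\rho\dd r$ forward to $\dd x$. For a.e. $x$, there is exactly one $r$ with $X(t,r)=x$, and $\hat\rho(t,r)>0$ there. Define $(v,u)(t,x):=(1/\hat\rho,\hat m/\hat\rho)(t,r)$.

Let $F\in C_c((0,\infty)\times\R)$ and $\varphi\in C_c([0,\infty)\times\R)$. By dominated convergence,
\begin{align*}
\iint\varphi F(v^\e,u^\e)\dd x\dd t&=\iint\varphi(t,X^\e)F\Big(\frac1{\hat\rho^\e},\frac{\hat m^\e}{\hat\rho^\e}\Big)\hat\rho^\e\dd r\dd t\\
&\longrightarrow\iint_{\{\hat\rho>0\}}\varphi(t,X)F\Big(\frac1{\hat\rho},\frac{\hat m}{\hat\rho}\Big)\hat\rho\dd r\dd t=\iint\varphi F(v,u)\dd x\dd t .
\end{align*}
The same holds for $F^2$, so $F(v^\e,u^\e)\to F(v,u)$ in $L^2_\loc$. Letting $F$ run through a countable dense family, we get $(v^\e,u^\e)\to(v,u)$ a.e. along a subsequence.

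\smallskip
\noindent\emph{Step 3. The volume measure.} By \eqref{basic2}, the measures $v^\e(t)\dd x$ are locally bounded, and $t\mapsto\int v^\e\varphi\dd x$ is uniformly Lipschitz for each $\varphi\in C_c^1(\R)$. The Arzel\`a--Ascoli theorem gives the weakly-$*$ continuous limit $\bv(t)$. Passing to the limit in
\[
\iint\varphi v^\e\dd x\dd t=\iint\varphi(t,X^\e)\dd r\dd t
\]
shows that, for a.e. $t$, $\bv(t)$ is the push-forward of $\dd r$ by $X(t,\cdot)$. The set $\{\hat\rho>0\}$ contributes $v\dd x$. The set $\{\hat\rho=0\}$ is mapped to a null set, so its contribution is singular.
\end{proof}

\subsection{Compactness of the temperature}
The following argument is a compactness-in-measure argument of the kind studied in \cite{RS}.

\begin{lemma}\label{L:theta}
Along a further subsequence, $\log\theta^\e(t)\to\log\theta(t)$ locally uniformly in $x$ for a.e. $t$, and $\log\theta^\e\rightharpoonup\log\theta$ in $L^2(0,T;H^1(K))$ for all $T$ and $K$.
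\end{lemma}

\begin{proof}
By \eqref{basic} and \eqref{heatest}, the sources in \eqref{entropy} are bounded in $L^1$. The flux is locally bounded in $L^1$ as well, since $|k\theta_x/\theta|\le k+k\theta_x^2/\theta^2$. With \eqref{dom}, this shows that $t\mapsto\int s^\e\varphi\dd x$ is bounded in $BV([0,T])$ for each $\varphi\in C_c^1(\R)$. By Helly's theorem, we may assume that these functions converge at every $t$, for all $\varphi$ in a countable family that separates Radon measures.

Set $N^\e(t):=\|(\log\theta^\e)_x(t)\|$. By \eqref{basic}, $N^\e$ is bounded in $L^2(0,T)$. Fix $t$, and suppose that $N^\e(t)$ stays bounded along some subsequence. By \eqref{basic2}, $\log\theta^\e(t)$ is bounded and equicontinuous along it. If $\log\theta_*$ is a locally uniform limit point, then along the corresponding subsequence
\[
s^\e(t)\dd x\overset{*}{\rightharpoonup}c_v\log\theta_*\dd x+Q'(\theta_*)\bv(t).
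\]
Suppose that $\theta_{**}$ is obtained in the same way from another subsequence. By the previous paragraph,
\[
c_v(\log\theta_*-\log\theta_{**})\dd x+\big(Q'(\theta_*)-Q'(\theta_{**})\big)\bv(t)=0 .
\]
As $Q'$ is nondecreasing and $\bv(t)\ge0$, the open sets $\{\theta_*>\theta_{**}\}$ and $\{\theta_*<\theta_{**}\}$ are empty. Thus $\theta_*=\theta_{**}$.

It follows that, for every $t$, $M$, and $K$,
\[
\mathbf 1_{\{N^\e(t)\le M,\ N^{\e'}(t)\le M\}}\,\min\big\{1,\|\log\theta^\e(t)-\log\theta^{\e'}(t)\|_{C(\overline K)}\big\}\to0\qquad\text{as }\e,\e'\to0 .
\]
By dominated convergence, the integral of this quantity over $(0,T)$ tends to zero. Moreover, $|\{t\le T:N^\e(t)>M\}|\le CM^{-2}$. Hence $\log\theta^\e$ is a Cauchy sequence in measure on $(0,T)$ with values in $C(\overline K)$, and a subsequence converges for a.e. $t$. The weak convergence follows from \eqref{basic}--\eqref{basic2}.
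\end{proof}

\subsection{Proof of Theorem \ref{T2}}
We take the subsequence of Lemmas \ref{L:vu}--\ref{L:theta} and pass to the limit in the weak forms of \eqref{NSF} and \eqref{entropy}. All norms are taken on $(0,T)\times K$.

\smallskip
\noindent\emph{Step 1. Mechanical terms.} By Lemma \ref{L:cubic}, $u^\e$, $(u^\e)^2$, and $(v^\e)^{1-\gamma}=(y^\e)^2$ converge in $L^1$. The function $P(v^\e)(1+|u^\e|)$ is uniformly bounded on $\{U^\e\le M\}$. By \eqref{flux}, its integral over $\{U^\e>M\}$ is at most $CM^{-a}$. Hence
\[
P(v^\e)\to P(v),\qquad P(v^\e)u^\e\to P(v)u\qquad\text{in }L^1 .
\]
The viscous fluxes $\e\rho^\e u^\e_x$ and $\e\rho^\e u^\e u^\e_x$ tend to zero in $L^1$ by \eqref{flux}.

\smallskip
\noindent\emph{Step 2. Thermal terms.} The functions $\theta^\e$, $k^\e$, $Q(\theta^\e)$, $Q'(\theta^\e)$, and $R(\theta^\e)$ are bounded in absolute value by $C\Theta^\e(t)^{n+1}$. By \eqref{heatest}, this majorant is bounded in $L^{p_2}(0,T)$ with $p_2=\frac{4n+7}{4n+4}>1$. So these functions, as well as $Q(\theta^\e)u^\e$ and $\log\theta^\e$, converge in $L^1$.

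Let $F$ be $R$ or $Q'$, and let $\varphi$ be continuous with compact support. For a.e. $t$, the locally uniform convergence of $\theta^\e(t)$ gives
\[
\int\varphi F(\theta^\e)v^\e\dd x\to\int\varphi F(\theta)\dd\bv(t).
\]
The left side is bounded by $C\Theta^\e(t)^{n+1}$, so the convergence holds in $L^1(0,T)$. Thus $E^\e\to\mathbf E$ and $s^\e\to\mathbf S$ as measures in $(t,x)$.

\smallskip
\noindent\emph{Step 3. Heat fluxes.} We use a consequence of Egorov's theorem: if $f^\e\to f$ a.e., $z^\e\rightharpoonup z$ in $L^2$, and $f^\e z^\e$ is equi-integrable, then $f^\e z^\e\rightharpoonup fz$ in $L^1$. Take $z^\e=(\log\theta^\e)_x$, and let $f^\e$ be $\sqrt{k^\e}$ or $k^\e\theta^\e$. By \eqref{basic} and \eqref{heatest},
\[
\frac{\sqrt{k^\e}\,\theta^\e_x}{\theta^\e}\rightharpoonup\frac{\sqrt k\,\theta_x}{\theta}\ \text{ in }L^2,\qquad k^\e\theta_x^\e\rightharpoonup k\theta_x\ \text{ in }L^\ell .
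\]
Since $\sqrt{k^\e}\to\sqrt k$ in $L^2$, we also have $k^\e\theta^\e_x/\theta^\e\rightharpoonup k\theta_x/\theta$ in $L^1$.

\smallskip
\noindent\emph{Step 4. Conclusion.} Steps 1--3 and \eqref{A3} give properties (i) and (ii) of Definition \ref{def}. For (iii), we drop the nonnegative viscous term in \eqref{entropy} and use the weak lower semicontinuity of the $L^2$ norm.

For (iv), write $H=(\kappa+\Lambda(\theta))v+H_1$, where $H_1$ is continuous and bounded below. Let $\chi\in C_c(\R)$ with $0\le\chi\le1$. For a.e. $t$,
\[
\int\chi\big(\kappa+\Lambda(\theta^\e)\big)v^\e\dd x\to\int\chi\big(\kappa+\Lambda(\theta)\big)\dd\bv(t),
\]
and Fatou's lemma applies to $\chi H_1$. We use \eqref{basic}, \eqref{A3}, and Step 3, and then let $\chi\uparrow1$. This proves Theorem \ref{T2}, and hence Theorem \ref{T1}. \qed

\medskip
We finally justify Remark \ref{R:Euler}. By Lemma \ref{L:theta}, $\theta^\e(t,X^\e)\to\hat\theta:=\theta(t,X)$ a.e. For every bounded measurable set $A$,
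\[
\int_A\hat\rho^\e(\hat u^\e)^2\dd r\dd t\le\Big(\int_A\hat\rho^\e\dd r\dd t\Big)^{1/3}\Big(\int_A\hat\rho^\e|\hat u^\e|^3\dd r\dd t\Big)^{2/3}.
\]
Hence $\hat\rho^\e(\hat u^\e)^2\to\hat m^2/\hat\rho$ in $L^1_\loc$, where the limit is set to zero on $\{\hat\rho=0\}$. The pressure converges by \eqref{flux} and \eqref{heatest}, and $\e\hat u^\e_r\to0$ in $L^2$. Therefore, in the sense of distributions on $(0,\infty)\times\R$,
\begin{equation}\label{Eul}
\hat\rho_t+\hat m_r=0,\qquad\hat m_t+\Big(\frac{\hat m^2}{\hat\rho}+\kappa\hat\rho^\gamma+Q(\hat\theta)\Big)_r=0 .
\end{equation}

\appendix

\section{Construction of the Approximate Initial Data}\label{AppA}

\begin{lemma}
If \eqref{E0} holds, there are data satisfying \eqref{A1}--\eqref{A3}.
\end{lemma}

\begin{proof}
For $j\ge1$, replace $(v_0,u_0,\theta_0)$ by $(1,0,1)$ outside the set
\[
\big\{x:\ |x|+|u_0|+|\log v_0|+|\log\theta_0|\le j\big\}.
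\]
By \eqref{dom} and dominated convergence, the truncated data satisfy \eqref{A3} as $j\to\infty$. For fixed $j$, they take values in a compact convex subset of $(0,\infty)\times\R\times(0,\infty)$, and they equal $(1,0,1)$ outside a bounded interval. Their mollifications share these properties and converge a.e. Choosing the mollification radius small enough, we obtain smooth data $(v_{0,j},u_{0,j},\theta_{0,j})$ that satisfy \eqref{A1}, and \eqref{A3} as $j\to\infty$.

Let the index $j=0$ denote the constant state. Choose $j(\e)\to\infty$ so slowly that $\e\|(\log v_{0,j(\e)})_x\|\le1$. Then \eqref{A2} holds as well.
\end{proof}

\section{Global Solutions of the Viscous System}\label{AppB}

\begin{lemma}\label{L:global}
Assume $(\mathcal H.1)$--$(\mathcal H.3)$ and fix $\e\in(0,1]$. For data satisfying \eqref{A1}, system \eqref{NSF} has a strong solution on $[0,T]$ for every $T>0$.
\end{lemma}

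\begin{proof}
The standard local theory for one-dimensional viscous, heat-conducting flow (see \cite{AKM,Kawashima}) gives a strong solution for a short time. This time depends only on the $H^1$ norms in \eqref{A1} and on positive lower bounds for $v_0^\e$ and $\theta_0^\e$. It is therefore enough to bound these quantities on any interval of existence $[0,T']\subset[0,T]$, independently of $T'$.

In this proof, $C$ may depend on $\e$, $T$, and the data. The estimates of \S\ref{S3} hold on $[0,T']$ and give
\[
C^{-1}\le v\le C,\qquad\|v-1\|+\|v_x\|+\|u\|\le C,\qquad\int_0^{T'}\|u_x\|^2\dd t\le C .
\]

\noindent\emph{Step 1. The velocity.} Put $j:=k\theta_x$ and
\[
Y:=1+\int_0^{T'}\|j\|^2\dd t,\qquad Z:=1+\sup_{[0,T']}\|u_x\|^2+\int_0^{T'}\|u_{xx}\|^2\dd t .
\]
Multiplying the momentum equation by $-u_{xx}$, we get
\[
\frac{\rm d}{{\rm d}t}\|u_x\|^2+C^{-1}\|u_{xx}\|^2\le C\big(1+\|u_x\|_{L^\infty}^2+\|j\|^2\big).
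\]
Since $\|u_x\|_{L^\infty}^2\le2\|u_x\|\|u_{xx}\|$, it follows that $Z\le CY$.

Next take $b=(\theta^{n+1}-2^{n+1})_+$ in \eqref{renorm}, and use \eqref{basic} on $\{\theta\le2\}$. This gives
\[
Y\le C+C\int_0^{T'}\Theta^{n+1}\big(\|u_x\|^2+\|j\|\big)\dd t\le C+C\|\Theta^{n+1}\|_{L^2(0,T')}\big(Z^{\frac12}+Y^{\frac12}\big).
\]
By \eqref{basic2},
\[
\Theta^{n+\frac32}\le C+C\int_{\{\theta\ge2\}}\theta^{n+\frac12}|\theta_x|\dd x\le C(1+\|j\|).
\]
Hence $\|\Theta^{n+1}\|_{L^2(0,T')}\le CY^{\frac{n+1}{2n+3}}$. Since $\frac{n+1}{2n+3}<\frac12$, we conclude that $Y+Z\le C$. In particular, $\Theta^{n+1}$ and $\|u_x\|_{L^\infty}$ are bounded in $L^2(0,T')$.

\smallskip
\noindent\emph{Step 2. Pointwise bounds for the temperature.} Let $d:=(c_v+v\theta Q'')^{-1}\le c_v^{-1}$. Equation \eqref{heat} becomes
\[
\theta_t-d\,(k\theta_x)_x=-dQ'u_x\,\theta+\e d\rho u_x^2 .
\]
The coefficient $dQ'u_x$ and the nonnegative source $\e d\rho u_x^2$ are bounded in $L^1(0,T';L^\infty)$ by Step 1. Comparison with functions of $t$ alone yields $C^{-1}\le\theta\le C$. Then \eqref{basic} gives $\|\theta-1\|\le C$.

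\smallskip
\noindent\emph{Step 3. The temperature gradient.} We have $\theta_t=d(j_x+f)$, where $f:=\e\rho u_x^2-\theta Q'u_x$ is bounded in $L^2((0,T')\times\R)$. Also,
\[
j_t=(k\theta_t)_x-k_vv_x\theta_t+k_vu_x\theta_x .
\]
Testing with $j$, we obtain
\[
\frac{\rm d}{{\rm d}t}\|j\|^2+C^{-1}\|j_x\|^2\le C\|f\|^2+C\|j\|_{L^\infty}\big(\|j_x\|+\|f\|\big)+C\|u_x\|_{L^\infty}\|j\|^2 .
\]
The inequality $\|j\|_{L^\infty}^2\le2\|j\|\|j_x\|$ and Gr\"onwall's lemma give $\|\theta_x\|\le C$. This completes the proof.
\end{proof}

\end{document}
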